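\documentclass[11pt, reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath, amssymb, amsthm, enumitem, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Exotic contractible $4$-manifolds that are not related by surgery on a link of tori}
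\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct two homeomorphic, compact, contractible, smooth $4$-manifolds that are related neither by surgery on a link of tori nor by any sequence of surgeries on null-homologous tori. For manifolds with boundary, this answers a question of Stern in the negative. Both statements follow from a lower bound for the levels of arbitrary $5$-dimensional cobordisms: for each $h$ there is an exotic contractible pair such that every sequence of surgeries from one to the other passes through a manifold with $b^+ + \dim H_1(\,\cdot\,;\Z/2) > h$. No condition is imposed on the intermediate fundamental groups. The proof counts instantons modulo $2$ on a manifold with many Seifert fibered ends. An isoperimetric inequality divides these instantons into two classes, which surgeries with small $b^+$ cannot mix.
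\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a smooth, compact, oriented $4$-manifold. A \emph{torus surgery} on $W$ removes a copy of $T^2\times D^2$ from the interior and glues it back by a diffeomorphism of $T^3$. Logarithmic transforms and Luttinger surgeries are of this form. A knot surgery is a sequence of such surgeries on null-homologous tori, and many small exotic $4$-manifolds arise from null-homologous tori as well \cite{FS11}. Stern \cite{Ste06} asked whether any two homeomorphic, simply connected, smooth $4$-manifolds are related by a sequence of surgeries on null-homologous tori.

If arbitrary tori are allowed, the answer is yes, by Iwase \cite{Iwa90} and Baykur--Sunukjian \cite{BS13}. Surgery on an unknotted torus adds a summand $(S^1\times S^3)\#(S^2\times S^2)$, and by Wall's theorem \cite{Wal64} enough such summands make the two manifolds diffeomorphic. This argument uses two rounds of surgery, each along a link of disjoint tori, and the second round uses homologically essential tori. A true analogue of the Lickorish--Wallace theorem would use only one round.

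We show that both of these stronger statements fail for manifolds with boundary.

\begin{theorem}\label{thm:tori}
There exist homeomorphic, compact, contractible, smooth $4$-manifolds $C_0$ and $C_1$ such that no manifold diffeomorphic to $C_1$ can be obtained from $C_0$ by either of the following operations:
\begin{enumerate}[label=(\roman*)]
\item simultaneous surgery on finitely many disjoint tori;
\item a finite sequence of surgeries, each on a null-homologous torus.
\end{enumerate}
\end{theorem}

We deduce this from a statement about arbitrary surgeries. Define the \emph{height} of $W$ by
\[
\hgt(W)=b^+(W)+\dim H_1(W;\Z/2).
\]
A \emph{chain} is a finite sequence of $4$-manifolds such that, of any two consecutive terms, one is obtained from the other by surgery on an interior circle. The height of a chain is the largest height of its terms. A handle decomposition of an oriented cobordism, relative to the boundary and with connected levels, gives a chain.

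\begin{theorem}\label{thm:height}
For every $h\ge 0$, there exist homeomorphic, compact, contractible, smooth $4$-manifolds $C_0$ and $C_1$ such that every chain from $C_0$ to a manifold diffeomorphic to $C_1$ has height greater than $h$.
\end{theorem}

Thus the growth of first homology in the construction of Iwase and Baykur--Sunukjian cannot be avoided:

\begin{corollary}\label{cor:H1}
For every $d\ge0$, there exist $C_0$ and $C_1$ as above such that every sequence of torus surgeries from $C_0$ to a manifold diffeomorphic to $C_1$ passes through a manifold $W$ with $\dim H_1(W;\Z/2)>d$.
\end{corollary}

\begin{remark}
Kang \cite{Kan22} found an exotic contractible pair that survives one stabilization by $S^2\times S^2$. Stabilizations form a special kind of chain, so our pairs survive $h$ of them. A bound on stabilizations does not by itself give Theorem~\ref{thm:tori}, because torus surgeries can create arbitrarily complicated fundamental groups.
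\end{remark}

\begin{remark}
Our argument uses the boundary in an essential way. It does not settle the corresponding questions for closed manifolds.
\end{remark}

Our starting point was the work of Hakamada \cite{Hak26}. It bounds $b^+$ from below for spin fillings of connected sums of almost-rational homology spheres, and it obstructs cutting a counterexample to the $11/8$-conjecture along almost-rational homology spheres into pieces with small $b^+$. Theorem~\ref{thm:height} is an obstruction of the same type one dimension higher. The bounds in \cite{Hak26} come from the non-nilpotent Euler class of the sign representation of $\operatorname{Pin}(2)$. We use the class $w_3\in H^3(B\mathit{SO}(3);\Z/2)$ of instanton theory instead, because there the Chern--Simons functional provides a topological filtration.

Several ingredients come from earlier work. The use of $w_3$ goes back to Donaldson \cite{Don86}. It underlies Fr{\o}yshov's invariant $q_3$ \cite{Fro23} and the inequality of Daemi--Liu--Miller Eismeier \cite{DLM26}, and Proposition~\ref{prop:parity} is closely related to their calculation for connected sums of Poincar\'e spheres. Small-energy arguments on Brieskorn spheres are due to Furuta \cite{Fur90} and Fintushel--Stern \cite{FS90}; see also \cite{Dae20, NST24}. The relation between surgery on a circle and holonomy appears in \cite{DLVW22}. Lemma~\ref{lem:gap} is modeled on Peierls' argument for the Ising model.

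The idea of the proof is as follows. At each site of a large square grid we place two Brieskorn spheres, a left one and a right one. Two fillings $W_L$ and $W_R$ feed one unit of Chern--Simons energy per site into the left and the right spheres, respectively. Commutator relations impose an energy cost whenever neighboring left and right spheres both carry energy. A gradual change from left to right must therefore pay for a long domain wall, while a filling with $b^+\le n$ has only about $n$ units to spare.

\section{Instantons on $4$-manifolds with cylindrical ends}

In this section we state the standard analytic results that we use. References are \cite{Don02, Mil19}, and \cite{MMR94, DLVW22} for Fact~\ref{fact:circle}.

All connections have structure group $\mathit{SU}(2)$, and $\theta$ denotes the trivial connection. For a flat connection $\beta$ on a rational homology sphere $Y$, we write $\cs(\beta)\in\R/\Z$ for its Chern--Simons invariant, $h(\beta)$ for the dimension of its stabilizer, and $\varrho(\beta)$ for the $\rho$-invariant of $\ad\beta$ \cite{APS75}. All such $\beta$ in this paper are nondegenerate. The \emph{energy} of a connection on a region is $\cE=\frac1{8\pi^2}\int\operatorname{tr}(F\wedge F)$. A \emph{trajectory} is a nonconstant instanton on $\R\times Y$, counted up to translation.

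\begin{fact}\label{fact:index}
For a connection $A$ on $\R\times Y$ from $\beta$ to $\gamma$, we have $\cE(A)\equiv\cs(\beta)-\cs(\gamma) \pmod 1$ and
\begin{equation}\label{eq:index}
\ind A=8\cE(A)+\tfrac12\big(\varrho(\beta)-\varrho(\gamma)\big)-\tfrac12\big(h(\beta)+h(\gamma)\big).
\end{equation}
This fixes our sign conventions. Gluing along $\gamma$ adds the two indices and $h(\gamma)$. On a manifold with $b_1=0$ and rational homology sphere ends, the trivial connection has index $-3-3b^+$, and it is regular if $b^+=0$.
\end{fact}

\begin{fact}\label{fact:perturb}
By arbitrarily small holonomy perturbations, which do not change the flat limits, one can make all trajectories and all irreducible instantons regular. The same holds in generic one-parameter families. In particular, every trajectory has index at least $1$.
\end{fact}

From now on, ``instanton'' refers to the perturbed equation. Up to an error as small as we like, every segment of an end has nonnegative energy, and the energy on the compact part equals $\frac1{8\pi^2}\|F\|_{L^2}^2$. Perturbations are chosen after the other constants. We suppress these errors and state all estimates with room to spare.

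\begin{fact}\label{fact:compact}
Suppose that a sequence of instantons has energy less than $1/4$ on the compact part and on each end. Then a subsequence converges without bubbling to an instanton together with a finite string of trajectories on each end. The decay near each flat connection is exponential.
\end{fact}

\begin{fact}\label{fact:glue}
Let $A$ be a regular instanton with limit $\theta$ on an incoming end, and let $B$ be a regular trajectory of index $1$ from an irreducible connection to $\theta$. If $A$ is irreducible, the instantons near the broken instanton $(B,A)$ are parametrized by a neighborhood of $A$, a gluing parameter in $\mathit{SO}(3)$, and a large neck length. This description converges in $C^1$ as the length tends to infinity. If $A$ is trivial, they are parametrized by the length alone.
\end{fact}

\begin{fact}\label{fact:circle}
Let $X'$ be obtained from $X$ by surgery on a circle $\gamma$. Let $X_c$ be the complement of $\gamma$, with a cylindrical end on $S^1\times S^2$. Let $\cM^0$ be the moduli space on $X_c$ with trivial limit on this end. Its index is $3$ less than that on $X$, and generically it is regular at irreducible points. For long necks, gluing to the flat connections on $D^2\times S^2$ or $S^1\times D^3$ identifies a precompact open set of such points with
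\begin{itemize}
\item an open set in the moduli space of $X'$, and
\item an open set in the transversely cut locus $\{\Hol_\gamma=1\}$ in the moduli space of $X$.
\end{itemize}
Conversely, as the neck length tends to infinity, sequences in these two spaces that satisfy the energy bounds of Fact~\ref{fact:compact} have subsequences converging to instantons on $X_c$ with trivial limit on $S^1\times S^2$, possibly broken on the other ends.
\end{fact}

\section{Trajectories on surgeries on the trefoil}

Let $K$ be the left-handed trefoil, with meridian $\mu$ and longitude $\lambda$. Put
\[
Y_j=S^3_{-1/j}(K)=\Sigma(2,3,6j-1),\qquad c_j=\frac1{24(6j-1)}.
\]
For $j\ge2$ and $N\ge1$ coprime to $6$, put
\[
p=6j-1,\qquad q=Nj-1,\qquad P=Np-6,\qquad Y'=S^3_{-N/q}(K).
\]
Note that $6q=P+N$ and $pq=jP+1$, and that $Y'=Y_{j-1}$ when $N=1$. We use three negative definite cobordisms, each made of $2$-handles.
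\begin{itemize}
\item Surgery with coefficient $-1$ on a copy of $\lambda$ gives $Y_{j-1}\to Y_j$.
\item For $N>1$, surgery with coefficient $-N/(N-1)$ on $\lambda$ gives $Y_{j-1}\to Y'$, through a chain of $(-2)$-framed handles.
\item Surgery with coefficient $N$ on $\lambda\subset Y_j$ gives $Y'$. Its reversed trace $V\colon Y'\to Y_j$ has intersection form $\langle-N\rangle$. It is simply connected, since $\lambda$ and $\mu^{-1}\lambda^j$ both die in it.
\end{itemize}
The goal of this section is to show that, for large $N$, the cobordism $V$ loses very little energy and $Y'$ has very few relevant trajectories.

\subsection{Chern--Simons invariants}

An irreducible representation of the knot group sends $\mu$ to $e^{\pi u\mathbf i}$ and $\lambda$ to $e^{\pi(6u-1)\mathbf i}$, where $\frac16<u<\frac56$, and it is determined by $u$. Hence the nontrivial flat connections on $Y'$ are:
\begin{itemize}
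\item the irreducible connections $\beta_i$ with $u=(q+2i)/P$, where $0<N+12i<4P$;
\item the abelian connections $\zeta_i$ with $\mu\mapsto e^{2\pi i\mathbf i/N}$, where $0<i<N/2$.
\end{itemize}
The $\beta_i$ are nondegenerate because $Y'$ has three singular fibers \cite{FS90}. The $\zeta_i$ are nondegenerate because $\Delta_K$ does not vanish at any $N$-th root of unity.

The charge one instantons on $\R^4$ centered at the origin descend to $\R\times Y_1=(\mathbb C^2\setminus0)/2I$. They form a single regular trajectory, of index $1$ and energy $1/120$, from the defining representation of $2I$ to $\theta$. Any trajectory between these limits with this energy lifts to one of them.

\begin{lemma}\label{lem:cs}
Modulo $1$, we have
\[
\cs(\beta_i)=\frac{(N+12i)^2}{24NP}+\frac{i^2}N,\qquad \cs(\zeta_i)=\frac{i^2}N.
\]
In particular, every irreducible flat connection on $Y_j$ has $\cs\in(1+24\Z)c_j$.
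\end{lemma}

\begin{proof}
Write the holonomies of $\mu$ and $\lambda$ as $e^{2\pi x\mathbf i}$ and $e^{2\pi y\mathbf i}$. Put $x'=-Nx+qy$ and $y'=x-jy$. By \cite[Theorem 4.2]{KK90}, we have $\cs=\mp2\int y'\,dx'$ along a path of representations of the knot group starting at $\theta$. The trajectory on $Y_1$ shows that the upper sign is correct.

For $\zeta_i$, use the segment from $(0,0)$ to $(i/N,0)$. For $\beta_i$, go from $(0,0)$ to $(\frac1{12},0)$ and then along the irreducible arc. With $w=N+12i$, the two segments contribute $\frac N{144}$ and $\frac{pw^2}{144P}-\frac w{72}$. Since $Np=P+6$, their sum is $\frac{w^2}{24NP}+\frac{(w-N)^2}{144N}$. The last assertion is the case $N=1$.
\end{proof}

\begin{lemma}\label{lem:propagate}
Each $Y_j$ has an irreducible flat connection with an odd number of index $1$ trajectories to $\theta$ of energy $c_j$. The manifold $Y'$ has one with an odd number of index $1$ trajectories to $\theta$ of some energy at most $c_{j-1}$.
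\end{lemma}

\begin{proof}
The claim holds for $Y_1$. Suppose that it holds for a connection $\beta$ on $Y_{j-1}$. On the cobordism from $Y_{j-1}$ to $Y_j$ or to $Y'$, consider the $1$-dimensional moduli space from $\beta$ to $\theta$ with energy $c_{j-1}$.

A trajectory breaking off at the incoming end uses all of this energy, by Lemma~\ref{lem:cs}. What remains is flat and trivial on the outgoing end. It is therefore trivial, because the cobordism consists of $2$-handles. By Fact~\ref{fact:glue}, there is an odd number of such ends.

By additivity of the index, every other end consists of an instanton of index $0$ and one trajectory of index $1$ from an irreducible connection to $\theta$. So some irreducible connection has an odd number of such trajectories, of energy at most $c_{j-1}$. On $Y_j$ this energy must be $c_j$, since $c_{j-1}<25c_j$.
\end{proof}

\subsection{$\rho$-invariants}

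For $\nu\ge1$, define
\[
d(\nu)=-4\sum_{l=1}^{\nu-1}\big(\{lj/p\}-\tfrac12\big)-2\big(\{\nu j/p\}-\tfrac12\big),
\]
where $\{\cdot\}$ denotes the fractional part. This function does not depend on $N$, and
\begin{equation}\label{eq:d}
d(\nu+p)=d(\nu)+2,\qquad d(1)=d(p-1)=\tfrac23-\tfrac1{3p}.
\end{equation}

\begin{lemma}\label{lem:rho}
Let $\nu$ be the distance from $1+2ip$ to $P\Z$. Then
\[
\varrho(\beta_i)=\frac{11}3+2d(\nu)-\frac{4\nu^2}{pP}.
\]
With $b=2i$, we have $\varrho(\zeta_i)=4b(N-b)/N-2+\kappa$, where $|\kappa|\le4$, and $\kappa=0$ if $b<N/6$.
\end{lemma}

\begin{proof}
The manifold $Y'$ is Seifert fibered over $S^2(2,3,P)$. Deleting the cone points from the mapping cylinder gives a cobordism of signature $-1$ from three lens spaces to $Y'$. As in \cite{FS90}, the connection $\ad\beta_i$ extends over it with vanishing twisted signature. On the lens spaces of orders $2$ and $3$ it is the same for all $N$, $j$, and $i$. The third lens space has weights $(1,-q)$, and its generator $\mu$ acts through the angle $2\pi(q+2i)/P$, where $q+2i\equiv(1+2ip)q \pmod P$. By \cite{APS75}, we get $\varrho(\beta_i)=C\pm2D(\nu)$, where
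\[
D(\nu)=\frac2P\sum_{r=1}^{P-1}\cot\frac{\pi r}P\cot\frac{\pi rq}P\sin^2\frac{\pi r\nu q}P,
\]
and neither $C$ nor the sign depends on $N$, $j$, or $i$.

Let $((\cdot))$ be the sawtooth function. Eisenstein's formula
\[
((a/P))=-\frac1{2P}\sum_{r=1}^{P-1}\cot\frac{\pi r}P\sin\frac{2\pi ra}P
\]
gives $D(l+1)-D(l)=-2((lq/P))-2(((l+1)q/P))$. Since $q/P=j/p+1/(pP)$, we have $((lq/P))=\{lj/p\}-\frac12+\frac l{pP}$ for $0<l<P$. Hence $D(\nu)=d(\nu)-2\nu^2/(pP)$.

To find $C$ and the sign, take $N=1$ and $P\in\{5,11\}$. By Lemma~\ref{lem:cs}, only $\beta_0$ has $\cs=1/(24P)$. So Lemma~\ref{lem:propagate} and \eqref{eq:index} give $\varrho(\beta_0)=5-\frac2{3P}$. On the other hand, $D(1)=\frac23-\frac1{3P}$. Thus the sign is $+$ and $C=\frac{11}3$.

Finally, $\varrho(\zeta_i)$ differs from the corresponding invariant for the unknot by twice a Levine--Tristram signature of $K$ \cite{Gil81}. This is the term $\kappa$. For the unknot the surgered manifold is $\pm L(N,1)$, and the invariant is $\pm(4b(N-b)/N-2)$. Integrality of \eqref{eq:index} for $i=1$ forces the sign $+$.
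\end{proof}

\begin{proposition}\label{prop:input}
Let $M\ge3$, and let $p=6j-1$ be a prime with $p\equiv-1\pmod{8\cdot M!}$. Put $c=c_j$, $\alpha=\beta_0$, and $c'=N/(24P)$, so that $c'\searrow c$ as $N\to\infty$. For all large $N$ coprime to $6$, the following hold on $Y'$.
\begin{enumerate}[label=(\roman*)]
\item The trajectories from $\alpha$ to $\theta$ of energy $c'$ have index $1$, and their number is odd.
\item Every trajectory of energy at most $Mc$ that starts at $\alpha$ or $\theta$ is one of these.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove that, for large $N$, the only flat connections with $\varrho\le5$ and with $\cs$ in the window $[-(M+\frac12)c,\,2c]$ modulo $1$ are $\theta$ and $\alpha$. Here ``bounded'' means bounded independently of $N$.

Consider $\zeta_i$, and put $b=2i$. By Lemma~\ref{lem:rho}, either $b$ or $N-b$ is bounded. In the first case $\varrho=4b-2+O(1/N)>5$. In the second case $\cs=\pm\frac14+O(1/N)$, which is outside the window.

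Now consider $\beta_i$. Write $2i=Na+b$ with $|b|\le N/2$. Then $a$ is bounded, and $1+2ip\equiv1+6a+bp\pmod P$. So $\nu\ge p|b|-O(1)$. As $\nu\le P/2$, Lemma~\ref{lem:rho} and \eqref{eq:d} give $\varrho\ge2\nu/p-O(1)$. Hence $b$ is bounded. It follows that $0\le1+6a\le4p$ and
\[
\cs(\beta_i)=c\big((1+6a)^2+6pNa^2+12pab\big)+O(1/N).
\]
The integer in parentheses is therefore congruent modulo $24p$ to some $r\in[-M,2]$. This $r$ is $1$ modulo $6$ and is a square modulo $p$. By quadratic reciprocity, $-1,\dots,-M$ are not squares modulo $p$, so $r=1$.

Reducing modulo $4$ shows that $a$ is even. Thus $1+6a$ is $1$ modulo $12$ and $\pm1$ modulo $p$, so it is $1$ or $10p-1$ modulo $12p$. This forces $a=0$, and so $i$ is bounded. If $i\ne0$, then \eqref{eq:d} gives $d(|1+2ip|)\ge d(1)+2$, and $\varrho(\beta_i)>5$. This proves the claim.

The connection on $Y'$ given by Lemma~\ref{lem:propagate} has $0<\cs<2c$, and it has $\varrho\le5$ by \eqref{eq:index}. So it is $\alpha$, which proves (i). A trajectory as in (ii) has index at least $1$, so its endpoint has $\varrho\le5$ by \eqref{eq:index}. The endpoint also lies in the window, so it is $\alpha$ or $\theta$. Comparing energies modulo $1$ gives (ii).
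\end{proof}

\section{Construction of the fillings}\label{sec:construction}

Fix $n\ge0$ and put $M=2n+8$. By Dirichlet's theorem, choose $p=6j-1$ as in Proposition~\ref{prop:input}. Write $Y=Y_j$ and $c=c_j$, and note that $Mc<1/8$. Two further integers, $m$ and $N$, are chosen at the end of this section.

\subsection{The link}

Let $\Lambda=\{1,\dots,m\}^2$, $k=m^2$, and $O=\{L,R\}\times\Lambda$. We call $(L,x)$ and $(R,y)$ \emph{adjacent} if $|x-y|\le1$. In $\R^3\subset S^3$, place disjoint balls indexed by $o\in O$, each containing a left-handed trefoil $K_o$.

Join each adjacent pair of balls by a corridor, and run two disjoint arcs through it from the left trefoil to the right one. The two arcs are parallel except in the left ball. There we choose them so that the meridians $\mu_1,\mu_2$ based along them generate the knot group. On the right they determine the same meridian $\mu'$.

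A neighborhood of each arc is a ball that meets the trefoils in two trivial strands. Put in it a circle that forms the Borromean rings with these strands. The circle represents $[\mu_1,\mu']$ or $[\mu_2,\mu']$, and it bounds a disk in this ball once either strand is erased. Let $\mathcal C$ be the union of these circles. We take all these data from a fixed $\Z^2$-periodic picture.

Let $Z$ be the homology sphere obtained by $(-1/j)$-surgery on every $K_o$ and $(+1)$-surgery on every component of $\mathcal C$. Reversing the trace of the surgery on $\mathcal C$ gives a negative definite cobordism from $Z$ to $\#^{2k}Y$. Add $3$-handles along the boundaries of the $2k$ balls, and cap off the remaining $S^3$. We obtain a negative definite cobordism
\[
T\colon Z\longrightarrow\bigsqcup_{o\in O}Y_o,\qquad Y_o=Y,
\]
in which every component of $\mathcal C$ bounds a disk.

\subsection{The two fillings}

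If we erase the right trefoils, then $\mathcal C$ becomes a split unlink, and the surgered manifold is $\#^kY$. Attaching $(-1)$-framed handles along $j$ longitudes of each right trefoil gives a cobordism $U_L\colon\#^kY\to Z$ with form $\langle-1\rangle^{\oplus kj}$. Precede it by the natural cobordism $\bigsqcup^kY\to\#^kY$ and by $k$ copies of $V$. Then drill out an arc from each copy of $Y'$ to a point of $Z$ far from the grid. The result is a simply connected manifold $W_L$ with
\[
\partial W_L=Q=Z\,\#\,k(-Y').
\]
Exchanging the roles of left and right gives a second filling $W_R$ of $Q$.

\begin{lemma}\label{lem:homeo}
The identity of $Q$ extends to a homeomorphism $W_L\to W_R$.
\end{lemma}

\begin{proof}
Both manifolds are smooth and simply connected, with form $\langle-N\rangle^{\oplus k}\oplus\langle-1\rangle^{\oplus kj}$. The isometry that matches corresponding copies of $V$ induces the identity on $H_1(Q)=(\Z/N)^k$. Since $Q$ is a rational homology sphere, Boyer's theorem \cite{Boy86} realizes this isometry by a homeomorphism extending the identity.
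\end{proof}

Let $\widehat T$ be obtained from $Q\times I$ by attaching $3$-handles that split off the $k$ summands $-Y'$, then attaching $T$ to $Z$, and then adding cylindrical ends. It has $k$ incoming ends modeled on $Y'$, called \emph{inputs} and numbered $1,\dots,k$. It has $2k$ outgoing ends $[0,\infty)\times Y_o$, called \emph{outputs}. For any connected filling $W$ of $Q$, put
\[
X=W\cup_Q\widehat T.
\]
Then $H_1(X)=H_1(W)$ and $b^+(X)=b^+(W)$.

\subsection{Blocks}

We single out compact connected regions of two kinds. Each contains a collar of one or two of the slices $\{-1\}\times Y_o$, and lies outside the ends.
\begin{itemize}
\item For adjacent $o,o'$, the \emph{pair block} lies in $T$. It is a neighborhood of the two slices, the two balls, their corridor, and the disks bounded by the two corresponding components of $\mathcal C$.
\item For $W=W_L$ and a right index $o$, a small meridian of $K_o$ can be pushed from $Y_o$ through $T$ and $U_L$ to $\#^kY$, where it bounds a disk. The \emph{filling block} is a neighborhood of the slice and the resulting disk. For $W=W_R$, we use left indices instead.
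\end{itemize}

A flat connection on a filling block is trivial on $Y_o$, because the meridian normally generates $\pi_1(Y)$. A flat connection on a pair block is trivial on one of its two slices. Indeed, if it is nontrivial on the left slice, then it is irreducible there. The image of $\mu'$ is then central, so the connection is trivial on the right slice.

By periodicity, we can fix a metric on $\widehat T$, and extensions of it over $W_L$ and $W_R$, with two properties. Every block is isometric to one of finitely many models, and the number of blocks containing any given point is bounded. The models and this bound do not depend on $m$ or $N$.

\begin{lemma}\label{lem:block}
There is a constant $C_*$, independent of $m$, $N$, and $W$, with the following property. Suppose that a connection satisfies $|F^+|\le1$ and $\frac1{8\pi^2}\|F\|^2_{L^2}\le2Mc$ on the union of the blocks. Then all but at most $C_*$ blocks have a slice on which the Chern--Simons invariant is within $c/2$ of an integer.
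\end{lemma}

\begin{proof}
Consider connections on a model block with $|F^+|\le1$ and $\|F\|_{L^2}\to0$. By Uhlenbeck compactness, a subsequence converges in the interior, weakly in every $L^r_1$, to a flat connection. The Chern--Simons invariants of the slices converge as well. So there is an $\epsilon_0>0$ such that the conclusion holds on every block with $\|F\|_{L^2}^2<\epsilon_0$. Since the overlap is bounded, so is the number of other blocks.
\end{proof}

We now fix $m>20C_*+16M$. After that we fix $N$ so large that Proposition~\ref{prop:input} holds and
\begin{equation}\label{eq:slack}
k(c'-c)\le c.
\end{equation}

\section{An invariant of fillings with small $b^+$}

In this section, $W$ is a connected filling of $Q$ with $H_1(W;\Z/2)=0$ and $b^+=b^+(W)\le n$. Its fundamental group is otherwise arbitrary. All metrics on $X$ agree with the fixed one on $\widehat T$.

\subsection{Cut-down moduli spaces}

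For $S\subset\{1,\dots,k\}$, let $\cM_S$ be the moduli space of instantons on $X$ of energy $|S|c'$, with limit $\alpha$ on the inputs in $S$ and limit $\theta$ on all other ends. We write $\cM_J$ when $S=\{1,\dots,J\}$. For $S\ne\emptyset$, all these instantons are irreducible, and
\[
\dim\cM_S=4|S|-3-3b^+.
\]

Fix a base point in $\widehat T$, and paths in $\widehat T$ from it out along each end. For an instanton $A$, let $\g_A$ and $G_A$ be the fibers of the adjoint Lie algebra bundle and the adjoint group bundle at the base point. For $a\in S$, parallel transport from the limit $\alpha$ gives an oriented orthonormal frame $\phi_a\colon\R^3\to\g_A$.

Let $E_o(\tau)$ be the energy of $A$ on $[\tau,\infty)\times Y_o$, and put $E_o=E_o(0)$. Let $v_o(\tau)\in\g_A$ be the imaginary part of the holonomy around a meridian in $\{\tau\}\times Y_o$, transported to the base point. Choose a bump function $\chi$ that equals $1$ near $0$. We take its support so small that its width counts among the suppressed errors. For each odd $l$ with $0<l<M$, define
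\[
\sigma_{o,l}(A)=\int_0^\infty\chi\big(E_o(\tau)-lc\big)\,v_o(\tau)\,d\tau\in\g_A.
\]
These are the \emph{coordinates} of a vector $\sigma(A)$. We call an output $o$ \emph{excited} if some $\sigma_{o,l}$ is nonzero, and we write $I$ for the set of excited outputs.

\begin{lemma}\label{lem:energy}
Suppose that $A\in\cM_J$ and that $\sigma(A)$ has at least $J-n-2$ nonzero coordinates. Then:
\begin{enumerate}[label=(\roman*)]
\item the energy of $A$ outside the outputs is less than $Mc$, and so is each $E_o$;
\item $|I|>J-M$;
\item $\sum_{o\in I}|E_o-c|+\sum_{o\notin I}|E_o|<Mc$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $o\in I$ has $n_o$ nonzero coordinates, then one of them has $l\ge2n_o-1$. So $E_o\ge(2n_o-1)c$. Let $x=\sum_{o\in I}(E_o-c)\ge0$, and let $y\ge0$ be the energy outside the excited outputs. Then
\[
Jc'=|I|c+x+y,\qquad (J-n-2)c\le\sum_{o\in I}n_oc\le|I|c+x/2.
\]
With \eqref{eq:slack}, this gives $x/2+y\le(n+3)c$. All three claims follow.
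\end{proof}

\begin{lemma}\label{lem:limit}
Consider a sequence in $\cM_J$ that satisfies the hypothesis of Lemma~\ref{lem:energy}, with $|\sigma|$ bounded. Then a subsequence converges to some $A\in\cM_S$ with $S\subset\{1,\dots,J\}$, together with one trajectory from $\alpha$ to $\theta$ on each input in $\{1,\dots,J\}\setminus S$. The vectors $\sigma$, the holonomies, and the frames $\phi_a$ for $a\in S$ converge to those of $A$. If $\sigma(A)\ne0$, then $S\ne\emptyset$.
\end{lemma}

\begin{proof}
Fact~\ref{fact:compact} applies by Lemma~\ref{lem:energy}(i). On the inputs, Proposition~\ref{prop:input}(ii) allows only the stated trajectories.

Suppose that a trajectory breaks off on an output $o$. Then the sequence stays for arbitrarily long times near a flat connection $\beta$, with $E_o(\tau)$ close to a value in $(0,Mc)$. By Lemma~\ref{lem:cs}, $\beta$ is irreducible and this value is $lc$ with $l$ odd. The meridian is not central under $\beta$. So, by exponential decay, $v_o(\tau)$ equals a nonzero constant vector during these times, up to an error with bounded integral. The remaining times contribute a bounded amount to $\sigma_{o,l}$. Hence $|\sigma_{o,l}|\to\infty$, a contradiction.

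The convergence statements follow. If $S=\emptyset$, then $A$ has no energy, so $\sigma(A)=0$.
\end{proof}

Choose distinct real numbers $z_{o,l}$, and put $\psi_a(\sigma)=\sum_{o,l}z_{o,l}^{\,a-1}\sigma_{o,l}$ for $1\le a<k$. Vandermonde matrices are invertible, so there is an $\epsilon>0$ such that
\begin{equation}\label{eq:support}
|\sigma|\ge1\ \text{ and }\ |\psi_1(\sigma)|,\dots,|\psi_t(\sigma)|\le\epsilon
\quad\Longrightarrow\quad
\sigma\text{ has more than $t$ nonzero coordinates.}
\end{equation}

A \emph{section} of $\g_A$ or $G_A$ will mean a smooth section over each $\cM_S$ with $S\neq\emptyset$, continuous under the limits of Lemma~\ref{lem:limit}. Holonomies and the $\psi_a(\sigma)$ are examples. The imaginary parts of the holonomies of an irreducible connection span $\g_A$. By Sard's theorem, perturbing sections by small generic combinations of these makes them transverse on all $\cM_S$ at once.

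Let $s_a$ be such a perturbation of $\psi_a(\sigma)$, of size less than $\epsilon$. Let $H\cong\R P^2\subset\mathit{SO}(3)$ be the set of rotations by $\pi$. Choose generic $r\in(1,2)$ and generic $g_a\in\mathit{SO}(3)$. We impose the following conditions on $A\in\cM_J$:
\begin{enumerate}[label=(C\arabic*)]
\item $|\sigma(A)|=r$;
\item $\phi_a^{-1}\phi_{a+1}\in g_aH$ for $1\le a<J$;
\item $s_1(A)=\dots=s_t(A)=0$;
\item $u\le2$ further conditions, each of the form $f(A)=0$ for a generic section $f$ of $\g_A$, or $f(A)=\pm1$ for a generic section $f$ of $G_A$.
\end{enumerate}
We require $t+u=J-1-b^+$. The total codimension is then $J+3(t+u)=\dim\cM_J$.

\begin{lemma}\label{lem:compact}
The solutions of \textup{(C1)--(C4)} form a finite set. Over a generic path of metrics, perturbations, and choices, they form a compact $1$-dimensional cobordism.
\end{lemma}

\begin{proof}
By \eqref{eq:support}, a solution has at least $t+1\ge J-n-2$ nonzero coordinates, so Lemma~\ref{lem:limit} applies. Suppose that a limit lies in $\cM_S$ and that $e=J-|S|\ge1$ inputs have broken. Then $S\ne\emptyset$, and $\dim\cM_S=\dim\cM_J-4e$. The limit satisfies all the conditions except at most $2e$ of those in (C2), each of which has codimension $1$. So it lies in a space of dimension at most $-2e$, or $1-2e$ over a path. This space is empty.
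\end{proof}

\subsection{Left and right instantons}

Now take $J=k$, and define the continuous function
\[
\mathfrak m(A)=\frac1c\sum_{x\in\Lambda}E_{(L,x)}.
\]
We call $A$ \emph{left} if $\mathfrak m(A)>k/2$, and \emph{right} if $\mathfrak m(A)<k/2$.

\begin{lemma}\label{lem:gap}
Every $A\in\cM_k$ that satisfies the hypothesis of Lemma~\ref{lem:energy} is left or right. For the fixed metric on $W_L$, every such $A$ is left. For the fixed metric on $W_R$, every such $A$ is right.
\end{lemma}

\begin{proof}
Let $I_L,I_R\subset\Lambda$ be the sets of sites whose left and right outputs are excited. By Lemma~\ref{lem:energy},
\[
|I_L|+|I_R|>k-M,\qquad \big|\mathfrak m(A)-|I_L|\big|<M.
\]
For an excited output, the Chern--Simons invariant of its slice lies in $(c/2,2Mc)$ modulo $1$. By Lemma~\ref{lem:block}, at most $C_*$ adjacent pairs have both members excited. In particular $|I_L\cap I_R|\le C_*$, so at most $M+C_*$ sites lie in neither set. Therefore the number of grid edges from $I_L$ to its complement is at most
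\[
C_*+4(M+C_*)<m/4.
\]

On the other hand, a subset of $\Lambda$ of size between $k/4$ and $3k/4$ has at least $m/4$ boundary edges. Indeed, if it has both a full row and an empty row, then every column contains a boundary edge. If it has no full row, then each of its at least $m/4$ nonempty rows contains one. If it has no empty row, we apply this to the complement.

So $|I_L|<k/4$ or $|I_L|>3k/4$. Since $k/4>M+C_*$, we get $\mathfrak m(A)\ne k/2$. For $W_L$, the filling blocks give $|I_R|\le C_*$, and hence $|I_L|>3k/4$. For $W_R$, they give $|I_L|\le C_*$.
\end{proof}

Thus each cobordism in Lemma~\ref{lem:compact} with $J=k$ is the disjoint union of a left part and a right part. The number of left solutions modulo $2$, which we call the \emph{left count}, is therefore unchanged by varying the metric on $W$, the perturbations, or the generic choices. It is also unchanged by homotopies of the sections in (C4).

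\begin{definition}
Let $\Phi(W)\in\Z/2$ be the left count with $J=k$ and $u=0$. It depends only on the diffeomorphism type of $W$ relative to $Q$.
\end{definition}

\subsection{Surgery on a circle}

\begin{proposition}\label{prop:surgery}
Suppose that $b^+(W)<n$, and let $W'$ be obtained from $W$ by surgery on any circle $\gamma$. Then $\Phi(W')=\Phi(W)$.
\end{proposition}

\begin{proof}
Note that $H_1(W';\Z/2)=0$ and $b^+(W')=b^+(W)+1$. For a based loop $\gamma$ in $X$, let $f_\gamma$ be a generic small perturbation of $\Hol_\gamma$. Let $n^\pm(\gamma)$ be the left count on $X$ with $u=1$ and the condition $f_\gamma=\pm1$. It depends only on the class of $\gamma$ in $\pi_1(X)$.

We may regard the last equation of (C3) as a condition of type (C4), and homotope it to the equation $\operatorname{Im}f_\gamma=0$. Since $\operatorname{Im}f_\gamma=0$ means $f_\gamma=\pm1$, we obtain
\begin{equation}\label{eq:pm}
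\Phi(W)=n^+(\gamma)+n^-(\gamma).
\end{equation}

Next we show that $n^-$ vanishes. Given two loops $\gamma,\delta$, let $n^{\varepsilon\varepsilon'}$ be the left count with $u=2$ and the conditions $f_\gamma=\varepsilon$ and $f_\delta=\varepsilon'$. The same homotopy argument, applied with $f_\delta$ and then with $f_\gamma$, gives
\[
n^-(\gamma)=n^{-+}+n^{--},\qquad n^-(\delta)=n^{+-}+n^{--}.
\]
To compute $n^-(\gamma\delta)$, we may use the section $f_\gamma f_\delta$ and homotope the last equation of (C3) to $\operatorname{Im}f_\delta=0$. The solutions then have $f_\gamma f_\delta=-1$ and $f_\delta=\pm1$. So
\[
n^-(\gamma\delta)=n^{-+}+n^{+-}=n^-(\gamma)+n^-(\delta).
\]
Thus $n^-$ is a homomorphism $\pi_1(X)\to\Z/2$. It is zero because $H_1(X;\Z/2)=0$.

It remains to show that $\Phi(W')=n^+(\gamma)$. Both counts use (C1)--(C3) with $t=k-2-b^+(W)$. Impose these conditions on the moduli space $\cM^0$ of Fact~\ref{fact:circle}, choosing all perturbations away from the neck. For generic choices, the dimension count of Lemma~\ref{lem:compact} shows that the solutions are regular and finite in number, and that there are no broken ones.

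The estimates of Lemma~\ref{lem:energy} do not depend on the neck length. So for long necks, Fact~\ref{fact:circle} identifies this finite set with the solutions on $X'$, and also with the solutions on $X$ that satisfy $\Hol_\gamma=1$. These identifications preserve left and right, because $\mathfrak m$ converges as the neck grows. With \eqref{eq:pm}, this completes the proof.
\end{proof}

\section{Calculation of the invariant}

\begin{proposition}\label{prop:parity}
We have $\Phi(W_L)=1$ and $\Phi(W_R)=0$.
\end{proposition}

\begin{proof}
The second equality follows from Lemma~\ref{lem:gap}. For $W=W_L$, the manifold $X$ is simply connected and has $b^+=0$. Let $\cN_J\subset\cM_J$ be the finite set defined by (C1)--(C3) with $t=J-1$. By Lemma~\ref{lem:gap}, all points of $\cN_k$ are left. So it suffices to prove by induction that $|\cN_J|$ is odd.

For $J=1$, the set $\{A\in\cM_1:|\sigma(A)|\le r\}$ is a $1$-manifold with boundary $\cN_1$. By Lemma~\ref{lem:limit}, each of its ends consists of a trajectory from $\alpha$ to $\theta$ and a flat connection on $X$. That connection is trivial, and hence regular. By Fact~\ref{fact:glue} and Proposition~\ref{prop:input}(i), the number of ends is odd. So $|\cN_1|$ is odd.

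Now let $J\ge2$, and fix a unit vector $\mathbf e\in\R^3$. Let $\mathcal P$ be the set of pairs $(A,\xi)\in\cM_J\times[0,\infty)$ that satisfy (C1), (C2), and
\[
s_1(A)=\dots=s_{J-2}(A)=0,\qquad s_{J-1}(A)+\xi\,\phi_J(\mathbf e)=0.
\]
Generically, $\mathcal P$ is a $1$-manifold with boundary $\cN_J$. The function $\xi=|s_{J-1}|$ is bounded on $\mathcal P$, and Lemma~\ref{lem:limit} applies by \eqref{eq:support}. Consider an end of $\mathcal P$, with limit $A\in\cM_S$.

If $J\in S$, the dimension count of Lemma~\ref{lem:compact} gives a contradiction. So $J\notin S$, and $A$ satisfies those defining conditions of $\cN_{J-1}$ that make sense on $\cM_S$. The same count then shows that $S=\{1,\dots,J-1\}$ and $A\in\cN_{J-1}$.

Conversely, fix $A\in\cN_{J-1}$ and a trajectory from $\alpha$ to $\theta$ on input $J$. By Fact~\ref{fact:glue}, the gluing parameter can be identified with the frame $\phi_J$, which is arbitrary. The set $\cN_{J-1}$ does not depend on $s_{J-1}$ or $g_{J-1}$, so we may assume that these are generic at $A$. The two remaining conditions become
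\[
\phi_J(\mathbf e)=-\frac{s_{J-1}(A)}{|s_{J-1}(A)|},\qquad \phi_{J-1}^{-1}\phi_J\in g_{J-1}H.
\]
Exactly one rotation by $\pi$ takes $\mathbf e$ to a given unit vector other than $-\mathbf e$, and it is a transverse solution. Hence each such pair of $A$ and a trajectory gives exactly one end of $\mathcal P$. The number of trajectories is odd, so $|\cN_J|\equiv|\cN_{J-1}|\pmod2$.
\end{proof}

\begin{theorem}\label{thm:relative}
Suppose that $n\ge2h+1$. Then every chain from $W_L$ to $W_R$ relative to $Q$ has height greater than $h$.
\end{theorem}

\begin{proof}
Let $W_L=W_0,W_1,\dots,W_s=W_R$ be a chain of height at most $h$. In each $W_i$, choose disjoint framed circles $\Gamma_i$ that form a basis of $H_1(W_i;\Z/2)$. Let $W_i^\circ$ be the result of surgery on them. Surgery on a circle raises $b^+$ by at most $1$, so $H_1(W_i^\circ;\Z/2)=0$ and $b^+(W_i^\circ)\le h$.

By symmetry, suppose that $W_{i+1}$ is obtained from $W_i$ by surgery on $\gamma$. By general position, $\Gamma_i$ and $\Gamma_{i+1}$ can be made disjoint from each other and from the surgery region. Surgery on $\Gamma_i\cup\gamma\cup\Gamma_{i+1}$ gives a manifold that is reached from each of $W_i^\circ$ and $W_{i+1}^\circ$ by at most $h+1$ surgeries on circles. Proposition~\ref{prop:surgery} gives $\Phi(W_i^\circ)=\Phi(W_{i+1}^\circ)$. Hence $\Phi(W_L)=\Phi(W_R)$, which contradicts Proposition~\ref{prop:parity}.
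\end{proof}

\section{Applications}

\subsection{Contractible manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Take $n=2h+1$. By Lemma~\ref{lem:homeo}, the product $W_L\times I$ is a topological $h$-cobordism from $W_L$ to $W_R$ relative to $Q$. The obstruction to smoothing it relative to its boundary lies in
\[
H^4(W_L\times I,\partial;\Z/2)\cong H_1(W_L;\Z/2)=0
\]
by \cite{KS77}. So $W_L$ and $W_R$ are smoothly $h$-cobordant relative to $Q$. By the cork theorem \cite{CFHS96, Mat96} (see also \cite{MS21}), $W_R$ is obtained from $W_L$, relative to $Q$, by regluing a contractible submanifold $C$ along a diffeomorphism $f$ of $\partial C$.

Akbulut and Ruberman \cite[Section 3]{AR16} construct a homology cobordism $B$ from $\partial C$ to a homology sphere $\Sigma$ with three properties:
\begin{itemize}
\item the map $\pi_1(\partial C)\to\pi_1(B)$ is an isomorphism;
\item there is a cobordism $B'$ with $B\cup_\Sigma B'\cong\partial C\times I$;
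\item every diffeomorphism of $\Sigma$ extends to a diffeomorphism of $B$ that is the identity on $\partial C$.
\end{itemize}
Put $C_0=C\cup B$ and $C_1=C\cup_fB$. These are contractible and have the same boundary, so they are homeomorphic by Freedman's theorem \cite{Fre82}.

Consider a chain from $C_0$ to a manifold diffeomorphic to $C_1$. By the third property, we may assume that it is a chain relative to $\Sigma$. Attach $B'$ and then $W_L\setminus\operatorname{int}C$ to each term. These pieces have $H_1=0$ and $b^+=0$, and they are attached along homology spheres, so the heights do not change. We obtain a chain from $W_L$ to $W_R$ relative to $Q$, and Theorem~\ref{thm:relative} applies.
\end{proof}

\subsection{Torus surgeries}

\begin{lemma}\label{lem:torus}
Suppose that $W$ has homology sphere boundary and that $W'$ is obtained from $W$ by a torus surgery. Then $b^+-b_1$ is the same for $W$ and $W'$, and they are joined by a chain of height at most $\hgt(W)+3$.
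\end{lemma}

\begin{proof}
The Euler characteristic and the signature are unchanged, which gives the first claim.

Let $E$ be the exterior of the torus. A filling of $E$ by $T^2\times D^2$ is determined by its meridian, which is a primitive class in $H_1(T^3)$. Its first homology is the quotient of $H_1(E)$ by this class. So for every filling, each of $b_1$, $b^+$, and $\dim H_1(\,\cdot\,;\Z/2)$ exceeds its value for $W$ by at most $1$.

Any two primitive classes are joined by a sequence in which consecutive terms belong to a common basis. For two such consecutive terms, the surgery is the product of $S^1$ with an integral Dehn surgery. Its trace is the product of $S^1$ with a $4$-dimensional $2$-handle, so it consists of one $2$-handle and one $3$-handle \cite{BS13}. The middle level is obtained from each of the two fillings by surgery on a circle, and this raises the height by at most $1$.
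\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:H1}]
Take $h=2d+3$ in Theorem~\ref{thm:height}. Every manifold $W$ obtained from $C_0$ by torus surgeries has $b^+=b_1\le\dim H_1(W;\Z/2)$. If this dimension stays at most $d$, then Lemma~\ref{lem:torus} gives a chain of height at most $h$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
Take $C_0$ and $C_1$ from Corollary~\ref{cor:H1} with $d=1$. All homology groups below have $\Z/2$ coefficients.

(i) Suppose that $C_1$ is obtained from $C_0$ by surgery on a link of tori with exterior $E$. Let $x_i,y_i\in H_1(E)$ be the old and the new meridians. Each of these two families spans $H_1(E)$, since both manifolds are contractible.

We perform the surgeries one at a time, replacing $x_i$ by $y_i$, in the following order. If the current meridians span $H_1(E)$, take any remaining index. If they span a hyperplane, take an index $i$ for which $y_i$ lies outside it. Such an index exists, and it has not been used yet. In both cases the current meridians together with $y_i$ span $H_1(E)$. So after $x_i$ is removed, the span has codimension at most $1$. Hence every intermediate manifold has $\dim H_1\le1$, which contradicts Corollary~\ref{cor:H1}.

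(ii) If a torus in $W$ is null-homologous, its meridian is nonzero in the homology of the exterior $E$. So $\dim H_1(E)=\dim H_1(W)+1$, and no surgery on this torus can decrease $\dim H_1$. Along a sequence of such surgeries that ends at $C_1$, we therefore have $H_1=0$ throughout. This again contradicts Corollary~\ref{cor:H1}.
\end{proof}

\end{document}
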